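\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Removable sets and Lipschitz harmonic capacity]{Removable sets and Lipschitz harmonic capacity \\ in Heisenberg and Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31C15 (Primary) 42B20, 31C05, 35R03, 28A78 (Secondary)}
\keywords{Painlev\'e problem, Lipschitz harmonic capacity, semiadditivity, Riesz transform, Heisenberg group}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\spt}{\operatorname{spt}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
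\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
We study removable sets for Lipschitz solutions of the sub-Laplace equation in the Heisenberg group, and in every Carnot group of homogeneous dimension at least $3$. We prove that a compact set is non-removable if and only if it supports a non-zero positive measure whose Riesz transform is a bounded function. In fact, Lipschitz harmonic capacity is comparable to its version for positive measures. This extends a theorem of Tolsa and Volberg. The proof is short, and uses no $L^{2}$-theory of singular integrals.

We then show that two other main features of the Euclidean theory break down. Lipschitz harmonic capacity is semiadditive only if the group is abelian. Moreover, two sub-Laplacians on a Heisenberg group have the same removable sets only if they are proportional. In particular, removability is not preserved by bi-Lipschitz automorphisms, even those arbitrarily close to the identity.
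\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{A Euclidean introduction to the removability problem}
A compact set $E \subset \R^{d}$ is called \emph{removable} if every locally Lipschitz function on an open set $D \supset E$ which is harmonic in $D \setminus E$ is harmonic in $D$. Describing these sets is the harmonic version of Painlev\'e's problem for bounded analytic functions. Let $R\nu$ be the Riesz transform of a distribution $\nu$, that is, the gradient of its Newtonian potential. The removable sets are the null sets of the \emph{Lipschitz harmonic capacity}
\begin{equation}\label{kappa}
\kappa(E) := \sup\{|\langle \nu,1 \rangle| : \nu \text{ a real distribution}, \ \spt \nu \subset E, \ \|R\nu\|_{\infty} \leq 1\},
\end{equation}
see \cite{MP}. Much easier to work with is the smaller quantity
\begin{equation}\label{kappaPlus}
\kappa_{+}(E) := \sup\{\mu(E) : \mu \text{ a positive measure}, \ \spt \mu \subset E, \ \|R\mu\|_{\infty} \leq 1\}.
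\end{equation}
Three of the central results of the Euclidean theory are the following.
\begin{itemize}
\item[(A)] The two capacities are comparable: $\kappa(E) \leq C\kappa_{+}(E)$.
\item[(B)] The capacity is \emph{semiadditive}: $\kappa(E \cup F) \leq C(\kappa(E) + \kappa(F))$.
\item[(C)] Bi-Lipschitz maps preserve removability.
\end{itemize}
In the plane, (A) and (B) follow from Tolsa's solution \cite{To03} of the problems of Painlev\'e and Vitushkin. In higher dimensions they are due to Volberg \cite{Vo}. Statement (C) comes from the work of Tolsa \cite{To05} in the plane, and of D\k{a}browski and Tolsa \cite{DT} in general.

All these proofs use a $T(b)$ theorem to convert the bound $\|R\nu\|_{\infty} \leq 1$ into the boundedness of $R$ on $L^{2}(\mu)$, for some positive measure $\mu$. A $T(b)$ theorem needs information on both the operator and its adjoint. In $\R^{d}$, the latter comes for free, because the Riesz kernel is odd.

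Consider now the first Heisenberg group $\He$, that is, $\R^{3}$ with the product
\begin{displaymath}
(x,y,t) \cdot (x',y',t') = (x + x',y + y',t + t' + \tfrac{1}{2}(xy' - x'y)).
\end{displaymath}
The Laplacian is replaced by the \emph{sub-Laplacian} $\Delta = X^{2} + Y^{2}$, where $X = \partial_{x} - \tfrac{y}{2}\partial_{t}$ and $Y = \partial_{y} + \tfrac{x}{2}\partial_{t}$, and the word ``Lipschitz'' refers to the sub-Riemannian distance. If $G$ is the fundamental solution of $-\Delta$, the Riesz transform is the group convolution $R\nu = \nu \ast K$ with the kernel $K = (XG,YG)$. Removability, $\kappa$, and $\kappa_{+}$ are then defined exactly as above. However, $K$ is no longer odd:
\begin{equation}\label{notOdd}
K(p) + K(p^{-1}) = \partial_{t}G(p)\,(-y,x), \qquad p = (x,y,t) \neq 0.
\end{equation}
So, the Euclidean approach does not get started.

\begin{question}\label{mainQ}
Which of the statements \textup{(A)}, \textup{(B)}, and \textup{(C)} are true in $\He$?
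\end{question}

The same question can be asked for any sub-Laplacian on any Carnot group; see Section \ref{s:prelim} for the definitions. The homogeneous dimension of the group will be denoted by $Q$, so $Q = 4$ in $\He$.

\subsection{Previous work}
The removability problem in Heisenberg groups was introduced by Chousionis and Mattila \cite{CM}. They showed that sets of zero $\calH^{Q - 1}$ measure are removable, that sets of dimension larger than $Q - 1$ are not, and that certain self-similar sets of positive $\calH^{Q - 1}$ measure are removable. Chousionis, Magnani, and Tyson \cite{CMT} extended these results to Carnot groups.

Later work has concentrated on the $L^{2}$-theory. Chousionis, F\"assler, and Orponen \cite{CFO} proved that the support of a $3$-regular measure $\mu$ on $\He$ is non-removable whenever $R$ is bounded on $L^{2}(\mu)$, and they applied this criterion to intrinsic $C^{1,\alpha}$-graphs. See \cite{CLZ} for groups of step two. F\"assler and Orponen \cite{FO} obtained $L^{2}$-boundedness on intrinsic Lipschitz graphs whose \emph{vertical oscillation} satisfies a Dini condition. That condition serves to control error terms containing $\partial_{t}$, such as the one in \eqref{notOdd}. Some condition is needed, since Chousionis, Li, and Young \cite{CLY} found an intrinsic Lipschitz graph in $\He$ on which $R$ is unbounded.

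These papers give sufficient conditions for removability or for non-removability. We are not aware of a published answer to any part of Question \ref{mainQ}, in any non-abelian group.

\subsection{New results}
We answer all three parts of Question \ref{mainQ}. The main theorem says that (A) is always true.

\begin{thm}\label{mainIntro}
For every sub-Laplacian on a Carnot group $\G$ with $Q \geq 3$, there is a constant $C$ such that
\begin{displaymath}
\kappa_{+}(E) \leq \kappa(E) \leq C\kappa_{+}(E), \qquad E \subset \G \text{ compact}.
\end{displaymath}
In particular, $E$ is non-removable if and only if it supports a non-zero positive measure $\mu$ with $R\mu \in L^{\infty}(\G)$.
\end{thm}

Nothing is assumed about the size or regularity of $E$. For $\G = \R^{d}$, $d \geq 3$, we obtain a proof of Volberg's theorem (A) which takes a few pages and needs no $T(b)$ theorem.

Theorem \ref{mainIntro} makes it easy to bound $\kappa$ from above, see Corollary \ref{dual}. We use this to disprove (B) and (C).

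\begin{thm}\label{semiIntro}
Fix a sub-Laplacian on a non-abelian Carnot group $\G$. For every $\epsilon > 0$, there are disjoint compact sets $E,F \subset \G$ such that
\begin{displaymath}
\kappa(E) + \kappa(F) < \epsilon\,\kappa(E \cup F).
\end{displaymath}
\end{thm}

In combination with \cite{To03,Vo}, this shows that $\kappa$ is semiadditive if and only if $\G$ is abelian.

\begin{thm}\label{rigidIntro}
Let $\Delta$ and $\Delta'$ be sub-Laplacians on the Heisenberg group $\He^{n}$, $n \geq 1$, which are not constant multiples of each other. Then there is a compact set which is removable for $\Delta'$ but not for $\Delta$.
\end{thm}

\begin{cor}\label{autoIntro}
Let $\lambda > 1$, and let $A$ be the automorphism $A(x,y,t) = (\lambda x,y/\lambda,t)$ of $\He$. There is a non-removable compact set $E \subset \He$ such that $A(E)$ is removable.
\end{cor}

The map $A$ is $\lambda$-bi-Lipschitz. Thus, no condition which is invariant under bi-Lipschitz maps, or just under the linear maps above, can characterise the removable sets in $\He$.

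\subsection{The ideas of the proofs}
Here is a model for the proof of Theorem \ref{mainIntro}. Let $\nu$ be smooth with $\|R\nu\|_{\infty} \leq 1$, and let $I = (-\Delta)^{-1/4}$. For any positive measure $\lambda$, the measure
\begin{displaymath}
\mu := (1 - I\lambda)\nu + (I\nu)\lambda
\end{displaymath}
has the same total mass as $\nu$, and it turns out that $|R\mu| \leq 1 + CI\lambda$. If $I\nu > 0$, we choose $\lambda$ to solve $(I\nu)\lambda = (1 - I\lambda)\nu_{-}$. The maximum principle gives $I\lambda \leq 1$, so $\mu = (1 - I\lambda)\nu_{+}$ is positive, and $R\mu$ is bounded. To deal with the sign changes of $I\nu$, we make the problem local by adding one variable. This device is borrowed from Caffarelli and Silvestre \cite{CS}; see \cite{FF} for Carnot groups. The estimate for $R\mu$ is a variant of Vitushkin's localisation lemma \cite{Vi}, with cut-off functions that decay slowly.

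Theorems \ref{semiIntro} and \ref{rigidIntro} exploit \eqref{notOdd}. On a Cantor set, the Riesz transform resembles a random walk, with one step for each generation. This picture is familiar from the planar theory, compare \cite{Ma,MTV}. For an odd kernel, the steps have mean zero. In a non-abelian group they can have a drift, whose direction depends on the shape of the set. We choose the shapes so that $R\mu$ is steered back towards the origin, while its adjoint wanders far away.

\section{Preliminaries}\label{s:prelim}

We write $A \lesssim B$ if $A \leq CB$, where $C$ depends only on the group, the sub-Laplacians, and other data declared to be fixed. We write $A \sim B$ if $A \lesssim B \lesssim A$. For the standard facts in Section \ref{ss:carnot}, see \cite{Fo,BLU}.

\subsection{Carnot groups and the Riesz kernel}\label{ss:carnot}
A \emph{Carnot group} $\G$ is a connected, simply connected Lie group whose Lie algebra is a finite direct sum $V_{1} \oplus V_{2} \oplus \cdots$ with $[V_{1},V_{j}] = V_{j + 1}$. Its identity is denoted by $0$, and its Haar measure by $dp$. For $r \neq 0$, the automorphism $\delta_{r}$ acts on $V_{j}$ as multiplication by $r^{j}$. We always assume that $Q := \sum j \dim V_{j} \geq 3$. This is automatic if $\G$ is non-abelian.

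A basis $X_{1},\ldots,X_{m}$ of left invariant vector fields in $V_{1}$ identifies $V_{1}$ with $\R^{m}$. It determines the gradient $\nabla = (X_{1},\ldots,X_{m})$, the sub-Laplacian $\Delta = \sum X_{i}^{2}$, and the left invariant sub-Riemannian distance $d$. We write $\|p\| = d(0,p)$. The open balls $B(p,r)$ have measure $cr^{Q}$. A distribution $u$ is a $1$-Lipschitz function if and only if $\|\nabla u\|_{\infty} \leq 1$.

Convolution is defined by $\nu \ast f(p) = \int f(q^{-1}p) \, d\nu(q)$. The fundamental solution $G$ of $-\Delta$ is smooth and positive outside $0$, and
\begin{displaymath}
G(p^{-1}) = G(p), \qquad G(\delta_{r}p) = |r|^{2 - Q}G(p), \qquad r \neq 0.
\end{displaymath}
For compactly supported distributions $\nu$, one has $\Delta(\nu \ast G) = (\Delta \nu) \ast G = -\nu$. We set $K := \nabla G$ and $R\nu := \nu \ast K = \nabla(\nu \ast G)$. Smoothness and homogeneity give
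\begin{equation}\label{kernelEst}
|K(p)| \lesssim \|p\|^{1 - Q}, \qquad |K(q^{-1}p) - K(p)| \lesssim \|q\|\|p\|^{-Q} \quad \text{for } \|q\| \leq \|p\|/2.
\end{equation}
For $V \in C_{c}(\G,\R^{m})$, the function $R^{\ast}V(q) := \int K(q^{-1}p) \cdot V(p) \, dp$ is bounded and continuous. Every finite signed measure $\mu$ satisfies
\begin{equation}\label{duality}
\int R\mu \cdot V \, dp = \int R^{\ast}V \, d\mu.
\end{equation}
Consequently, a bound $\|R\mu\|_{\infty} \leq C$ passes to weak limits of measures supported in a fixed compact set.

Finally, the symmetry of $G$ yields the general form of \eqref{notOdd}:
\begin{equation}\label{symPart}
v \cdot [K(p) + K(p^{-1})] = \frac{d}{dr}\Big|_{r = 0} G(\exp(-rv)\,p\,\exp(rv)), \qquad v \in V_{1}, \ p \neq 0.
\end{equation}

\subsection{Capacities and localisation}
We define $\kappa$ and $\kappa_{+}$ by \eqref{kappa} and \eqref{kappaPlus}. Both are monotone and left invariant, and they get multiplied by $r^{Q - 1}$ under $\delta_{r}$, $r > 0$. The next lemma is the usual form of Vitushkin's localisation.

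\begin{lemma}\label{localisation}
Let $u \colon \G \to \R$ be $1$-Lipschitz, and let $\varphi \in C_{c}^{\infty}(B(p,r))$ satisfy $|\varphi| + r|\nabla \varphi| + r^{2}|\Delta \varphi| \lesssim 1$. Then
\begin{displaymath}
\|R(\varphi \Delta u)\|_{\infty} \lesssim 1 \quad \text{and} \quad |\langle \Delta u,\varphi \rangle| \lesssim r^{Q - 1}.
\end{displaymath}
\end{lemma}

\begin{proof}
We may assume that $u(p) = 0$. By the product rule,
\begin{equation}\label{productRule}
\varphi \Delta u = \Delta(\varphi u) - g, \qquad g := 2\nabla \varphi \cdot \nabla u + u\Delta \varphi.
\end{equation}
Here $|g| \lesssim r^{-1}\chi_{B(p,r)}$. Both claims follow, since $R(\varphi \Delta u) = -\nabla(\varphi u) - Rg$ and $\langle \Delta u,\varphi \rangle = -\int g$.
\end{proof}

We record two consequences. First, a compactly supported positive measure $\mu$ with $\|R\mu\|_{\infty} \leq 1$ satisfies
\begin{equation}\label{growth}
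\mu(\overline{B}(p,r)) \lesssim r^{Q - 1}, \qquad p \in \G, \ r > 0.
\end{equation}
Second, \emph{$E$ is removable if and only if $\kappa(E) = 0$}. Indeed, if $\nu \neq 0$ is admissible in \eqref{kappa}, then $\nu \ast G$ shows that $E$ is non-removable. Conversely, let $u$ be locally Lipschitz in $D \supset E$, and harmonic in $D \setminus E$ but not in $D$. Choose $\varphi \in C_{c}^{\infty}(D)$ with $\langle \Delta u,\varphi \rangle \neq 0$. By \eqref{productRule}, a small multiple of $\varphi \Delta u$ is admissible in \eqref{kappa}, so $\kappa(E) > 0$.

\section{Cut-off functions with heavy tails}\label{s:cutoff}

In this section, we construct cut-off functions which decay like $\|p\|^{-\beta}$, where
\begin{displaymath}
\beta := Q - \tfrac{1}{2}.
\end{displaymath}
They have two useful properties. Their superpositions obey a maximum principle with constant exactly $1$, which leads to Lemma \ref{schrodinger}. They also satisfy a pointwise version of Lemma \ref{localisation}, namely Lemma \ref{mainLemma}. What matters about the exponent is that $Q - 1 < \beta < Q$.

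\subsection{An operator of Grushin type}
On the space $\X := \G \times \R$, with points $(p,s)$ and measure $dp \, ds$, consider
\begin{displaymath}
\calL := \partial_{s}^{2} + s^{2}\Delta = \partial_{s}^{2} + \sum_{i = 1}^{m} (sX_{i})^{2}.
\end{displaymath}
After the substitution $r = s^{2}/2$, this is a multiple of the Caffarelli--Silvestre extension operator for $(-\Delta)^{1/4}$. Since $\calL(s^{2}) > 0$, the operator $\calL$ satisfies the weak maximum principle on bounded open sets.

The vector fields $\partial_{s},sX_{1},\ldots,sX_{m}$ are linearly independent over $\R$. They satisfy H\"ormander's condition, because $[\partial_{s},sX_{i}] = X_{i}$. They are also homogeneous of degree $1$ for the dilations
\begin{displaymath}
D_{r}(p,s) := (\delta_{r^{2}}p,rs),
\end{displaymath}
whose Jacobian is $r^{2Q + 1}$. Sums of squares of vector fields with these three properties, in dimension at least $3$, have a global fundamental solution. Its existence is due to Biagi and Bonfiglioli \cite{BB}, and the global estimate below to Biagi, Bonfiglioli, and Bramanti \cite{BBB}. In our case the statement is as follows.

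\begin{thm}[\cite{BB,BBB}]\label{fundamental}
There is a positive symmetric function $\Gamma(x,y)$, smooth off the diagonal of $\X \times \X$ and locally integrable in each variable, such that
\begin{displaymath}
-\int_{\X} \Gamma(x,y)\calL\zeta(y) \, dy = \zeta(x), \qquad \zeta \in C_{c}^{\infty}(\X).
\end{displaymath}
It tends to $0$ as $y \to \infty$, uniformly for $x$ in compact sets. If $\varrho$ is the control distance of the vector fields, then $\Gamma(x,y) \lesssim \varrho(x,y)^{2}/|B_{\varrho}(x,\varrho(x,y))|$.
\end{thm}

The distance $\varrho$ induces the usual topology, and the measure of $\varrho$-balls is doubling, by \cite{NSW} and homogeneity. Summing over dyadic annuli, we obtain
\begin{equation}\label{nearDiagonal}
\int_{B_{\varrho}(x,r)} \Gamma(x,y) \, dy \lesssim r^{2}.
\end{equation}
By hypoellipticity and the maximum principle, $\Gamma$ is unique. It is therefore invariant under left translations in the $\G$-variable, and $\Gamma(D_{r}x,D_{r}y) = r^{-2\beta}\Gamma(x,y)$.

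\begin{definition}
For $x \in \X$, we set $\varphi_{x}(p) := \Gamma(x,(p,0))$, $p \in \G$.
\end{definition}

If $x = (q,s)$, then $\varphi_{x}(p)$ is a function of $(q^{-1}p,s)$. This function is smooth and positive outside the origin, and $D_{r}$-homogeneous of degree $-2\beta$. Writing $\ell := d(p,q) + s^{2}$, we infer that
\begin{equation}\label{phiEst}
\varphi_{x}(p) \sim \ell^{-\beta}, \qquad |\nabla \varphi_{x}(p)| \lesssim \ell^{-\beta - 1}, \qquad |\Delta \varphi_{x}(p)| \lesssim \ell^{-\beta - 2}.
\end{equation}

For a measure $\lambda$ on $\X$, we write $\Gamma\lambda(x) := \int \Gamma(x,y) \, d\lambda(y)$. We identify $\G$ with $\G \times \{0\}$, so that measures on $\G$ are also measures on $\X$.

\begin{lemma}\label{schrodinger}
Let $f_{0} \geq 0$ and $f_{1} \geq 0$ be bounded Borel functions with bounded supports in $\G$ and $\X$, respectively. Let $\sigma := f_{0} \, dp + f_{1} \, dp \, ds$. Then $\Gamma\sigma$ is continuous, and there is a continuous function $a \colon \X \to [0,1]$ such that
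\begin{displaymath}
a = 1 - \Gamma(a\sigma).
\end{displaymath}
\end{lemma}

\begin{proof}
We first note that
\begin{displaymath}
\lim_{r \to 0} \, \sup_{x \in \X} \int_{B_{\varrho}(x,r)} \Gamma(x,y) \, d\sigma(y) = 0.
\end{displaymath}
For the part with density $f_{1}$, this is \eqref{nearDiagonal}. For the part with density $f_{0}$, it follows from $\Gamma((q,s),(p,0)) \lesssim d(p,q)^{-\beta}$ and $\beta < Q$. Since $\Gamma$ is continuous off the diagonal, the potentials $\Gamma(h\sigma)$ with $|h| \leq 1$ are uniformly bounded and equicontinuous on compact sets. They also vanish at infinity.

Hence $h \mapsto (1 - \Gamma(h\sigma))_{+}$ is a continuous and compact self-map of the convex set $\{h \in C(\spt \sigma) : 0 \leq h \leq 1\}$. Let $h$ be a fixed point, given by Schauder's theorem, and put $\Phi := \Gamma(h\sigma)$. Then $\Phi < 1$ on $\{h > 0\}$, so $\Phi \leq 1$ on $\spt(h\sigma)$. The set $\{\Phi > 1\}$ is thus a bounded open set on which $\Phi$ is smooth and $\calL\Phi = 0$, and on whose boundary $\Phi = 1$. By the maximum principle, it is empty. So $a := 1 - \Phi$ takes values in $[0,1]$ and agrees with $h$ on $\spt \sigma$.
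\end{proof}

\subsection{A pointwise localisation estimate}
Fix a smooth probability density $\eta$ supported in $B(0,1)$. For $x = (q,s) \in \X$ with $s \neq 0$, let $\eta_{x}$ be the push-forward of $\eta \, dp$ under $p \mapsto q\,\delta_{s^{2}}(p)$. If $s = 0$, let $\eta_{x}$ be the unit point mass at $q$.

\begin{lemma}\label{mainLemma}
Let $\nu \in C_{c}^{\infty}(\G)$ be real with $\|R\nu\|_{\infty} \leq 1$. For $x = (q,s) \in \X$, define
\begin{equation}\label{defU}
U(x) := \int_{\G} \varphi_{x}\nu \, dp \quad \text{and} \quad \nu_{x} := \varphi_{x}\nu - U(x)\eta_{x}.
\end{equation}
Then $\nu_{x}$ is a signed measure of total mass zero, and
\begin{equation}\label{pointwise}
|R\nu_{x}(p)| \leq C_{1}\varphi_{x}(p), \qquad p \neq q,
\end{equation}
where $C_{1}$ does not depend on $\nu$, $x$, or $p$.
\end{lemma}

\begin{proof}
Only \eqref{pointwise} needs proof. The case $s = 0$ follows from the case $s \neq 0$ by dominated convergence, since $y \mapsto d(y,p)^{1 - Q}d(y,q)^{-\beta}$ is locally integrable for $p \neq q$. So, assume that $s \neq 0$. Replacing $\nu$ by $p \mapsto s^{2}\nu(q\,\delta_{s^{2}}(p))$, which leaves $\|R\nu\|_{\infty}$ unchanged, we reduce to the case $q = 0$ and $|s| = 1$. We abbreviate $\varphi := \varphi_{x}$, so that $\varphi(p) \sim (1 + \|p\|)^{-\beta}$.

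Let $u := \nu \ast G - \nu \ast G(0)$. Then $-\Delta u = \nu$, $|\nabla u| \leq 1$, and $|u(p)| \leq \|p\|$. By \eqref{productRule} and \eqref{phiEst},
\begin{displaymath}
\varphi\nu = g - \Delta(\varphi u), \qquad |g(p)| \lesssim (1 + \|p\|)^{-Q - 1/2}, \qquad |\nabla(\varphi u)| \lesssim \varphi.
\end{displaymath}
In particular, $\Delta(\varphi u)$ is integrable and vanishes at infinity. Testing it against a cut-off function at scale $r$ gives $O(r^{Q - 1 - \beta})$, so its integral is zero. Thus $\int g = U(x)$. Also, $\varphi u + \Delta(\varphi u) \ast G$ is harmonic and vanishes at infinity, so it is identically zero. It follows that
\begin{displaymath}
R\nu_{x} = \nabla(\varphi u) + R\tilde{g}, \qquad \tilde{g} := g - \Big(\int g\Big)\eta.
\end{displaymath}
The function $\tilde{g}$ has integral zero, and $|\tilde{g}(y)| \lesssim (1 + \|y\|)^{-Q - 1/2}$.

It remains to show that $|R\tilde{g}(p)| \lesssim (1 + \|p\|)^{-\beta}$. This is clear if $\|p\| \leq 1$. If $r := \|p\| > 1$, we write
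\begin{displaymath}
R\tilde{g}(p) = \int [K(y^{-1}p) - K(p)]\tilde{g}(y) \, dy
\end{displaymath}
and apply \eqref{kernelEst} in three regions. Up to constants,
\begin{itemize}
\item the ball $B(0,r/2)$ contributes $r^{-Q}\int_{B(0,r)} \|y\|^{1/2 - Q} \, dy \sim r^{1/2 - Q}$,
\item the ball $B(p,r/2)$ contributes $r^{-Q - 1/2}\int_{B(p,r)} d(y,p)^{1 - Q} \, dy \sim r^{1/2 - Q}$,
\item the rest of $\G$ contributes $r^{1 - Q}\int_{\|y\| \geq r/2} \|y\|^{-Q - 1/2} \, dy \sim r^{1/2 - Q}$.
\end{itemize}
Since $r^{1/2 - Q} = r^{-\beta}$, the lemma is proved.
\end{proof}

\section{Comparability of the two capacities}\label{s:main}

\subsection{A more precise statement}
Theorem \ref{mainIntro} is an immediate consequence of the next result, in which no mass is lost.

\begin{thm}\label{main}
Let $\nu$ be a compactly supported real distribution on $\G$ with $\|R\nu\|_{\infty} \leq 1$ and $\langle \nu,1 \rangle > 0$. Then there is a positive measure $\mu$ such that
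\begin{displaymath}
\spt \mu \subset \spt \nu, \qquad \mu(\G) = \langle \nu,1 \rangle, \qquad \|R\mu\|_{\infty} \leq 1 + C_{1}.
\end{displaymath}
If $\nu$ is a signed measure, one can also arrange that $\mu \leq \nu_{+}$.
\end{thm}

\subsection{Reduction to smooth densities}
Suppose that Theorem \ref{main} is known for $\nu \in C_{c}^{\infty}(\G)$. Let $\psi_{j}$ be smooth probability densities supported in $B(0,1/j)$. Given a general $\nu$, put $\nu_{j} := \psi_{j} \ast \nu \in C_{c}^{\infty}(\G)$. Then $\int \nu_{j} = \langle \nu,1 \rangle$, and $R\nu_{j} = \psi_{j} \ast R\nu$ is bounded by $1$. Every neighbourhood of $\spt \nu$ contains $\spt \nu_{j}$ for large $j$.

Let $\mu_{j}$ be the measure associated with $\nu_{j}$. By the remark after \eqref{duality}, any weak limit $\mu$ of a subsequence of $(\mu_{j})$ has the three required properties. If $\nu$ is a measure, then $\mu_{j} \leq (\nu_{j})_{+} \leq \psi_{j} \ast \nu_{+}$, and hence $\mu \leq \nu_{+}$.

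\subsection{Removing the negative part}
From now on, $\nu \in C_{c}^{\infty}(\G)$. Let $U = \Gamma\nu$ and $\nu_{x}$ be as in \eqref{defU}. The function $U$ is continuous on $\X$ by Lemma \ref{schrodinger}. By \eqref{phiEst}, we have $\varphi_{x}(p)/\varphi_{x}(0) \to 1$ as $x \to \infty$, uniformly for $p \in \spt \nu$. Thus
\begin{displaymath}
\lim_{x \to \infty} \frac{U(x)}{\varphi_{x}(0)} = \int \nu > 0,
\end{displaymath}
and the set $\{U \leq 0\}$ is compact. Fix a bounded open set $D \subset \X$ containing both $\{U \leq 0\}$ and $\spt \nu \times \{0\}$.

\subsubsection{The choice of a measure on $\X$}
Fix $\epsilon > 0$, and let $O := \{x \in D : U(x) < \epsilon\}$. For $N \geq 1$, apply Lemma \ref{schrodinger} with
\begin{displaymath}
f_{0}(p) := \frac{\nu_{-}(p)}{\max\{U(p,0),\epsilon\}} \quad \text{and} \quad f_{1} := N\chi_{O}.
\end{displaymath}
We obtain a function $a \colon \X \to [0,1]$ and a positive measure
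\begin{displaymath}
\lambda = \lambda_{0} + \lambda_{1} := af_{0} \, dp + af_{1} \, dp \, ds
\end{displaymath}
supported in $\overline{D}$, such that $\Gamma\lambda = 1 - a \leq 1$. Evaluating $\Gamma\lambda$ at a fixed point outside $\overline{D}$, we see that
\begin{equation}\label{massLambda}
\lambda(\X) \leq C_{D},
\end{equation}
with $C_{D}$ independent of $\epsilon$ and $N$. In particular, $\int_{O} a \leq C_{D}/N$.

Choose a non-negative $\zeta \in C_{c}^{\infty}(O)$, independent of $N$, with $\zeta = 1$ on $\{U \leq 0\}$. Since $\calL a = \lambda$ in the sense of distributions,
\begin{displaymath}
\lambda(\{U \leq 0\}) \leq \int \zeta \, d\lambda = \int_{O} a\,\calL\zeta \leq \frac{C_{D}\|\calL\zeta\|_{\infty}}{N}.
\end{displaymath}
We can therefore fix $N$ so large that
\begin{equation}\label{negativeU}
\int U_{-} \, d\lambda \leq \epsilon.
\end{equation}

\subsubsection{The modified measure}
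The measures $\nu_{x}$, $x \in \overline{D}$, have uniformly bounded total variations and supports. So, we may define
\begin{displaymath}
\tilde{\mu} := \nu - \int \nu_{x} \, d\lambda(x).
\end{displaymath}
Each $\nu_{x}$ has total mass zero, and
\begin{displaymath}
\int \varphi_{x}(p) \, d\lambda(x) = \Gamma\lambda(p,0) = 1 - a(p,0) \leq 1, \qquad p \in \G.
\end{displaymath}
Hence Lemma \ref{mainLemma} and Fubini's theorem give
\begin{equation}\label{tildeMu}
\tilde{\mu}(\G) = \int \nu \quad \text{and} \quad \|R\tilde{\mu}\|_{\infty} \leq 1 + C_{1}.
\end{equation}

We claim that $\tilde{\mu}$ is nearly positive. On $\G = \G \times \{0\}$, we have $a\nu_{-} = \max\{U,\epsilon\}\lambda_{0}$ by the choice of $f_{0}$. Recalling that $\eta_{x}$ is a point mass for $x \in \G \times \{0\}$, we compute
\begin{align*}
\tilde{\mu} & = a\nu + U\lambda_{0} + \int U(x)\eta_{x} \, d\lambda_{1}(x)\\
& = a\nu_{+} - (\epsilon - U)_{+}\lambda_{0} + \int U(x)\eta_{x} \, d\lambda_{1}(x).
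\end{align*}
Now $(\epsilon - U)_{+} \leq \epsilon + U_{-}$ everywhere, and $|U| \leq \epsilon + U_{-}$ on the set $O$, which carries $\lambda_{1}$. By \eqref{massLambda} and \eqref{negativeU}, the total variation of the last two terms satisfies
\begin{equation}\label{nearlyPositive}
\|\tilde{\mu} - a\nu_{+}\| \leq \int (\epsilon + U_{-}) \, d\lambda \leq (C_{D} + 1)\epsilon.
\end{equation}

\subsubsection{Conclusion}
Let $\epsilon \to 0$ along a sequence for which the functions $a(\cdot,0)$ converge weak-$\ast$ in $L^{\infty}(\G)$ to some $a_{\infty}$. Then $0 \leq a_{\infty} \leq 1$. By \eqref{nearlyPositive}, the measures $\tilde{\mu}$ converge weakly to $\mu := a_{\infty}\nu_{+}$. They are supported in a fixed compact set, so both statements in \eqref{tildeMu} pass to the limit. This proves Theorem \ref{main}, and with it Theorem \ref{mainIntro}. \qed

\subsection{A dual description}
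Theorem \ref{mainIntro} allows one to estimate $\kappa$ from above by checking a one-sided inequality on $E$.

\begin{cor}\label{dual}
For every compact set $E \subset \G$,
\begin{displaymath}
\kappa(E) \sim \inf\{\|V\|_{L^{1}} : V \in C_{c}(\G,\R^{m}), \ R^{\ast}V \geq 1 \text{ on } E\}.
\end{displaymath}
\end{cor}

\begin{proof}
We may assume that $E \neq \emptyset$. Let $\mu$ range over the probability measures on $E$. By \eqref{duality} and the minimax theorem,
\begin{displaymath}
\frac{1}{\kappa_{+}(E)} = \inf_{\mu} \sup_{\|V\|_{L^{1}} \leq 1} \int R^{\ast}V \, d\mu = \sup_{\|V\|_{L^{1}} \leq 1} \min_{E} R^{\ast}V.
\end{displaymath}
So, the infimum in the statement equals $\kappa_{+}(E)$, and Theorem \ref{mainIntro} applies.
\end{proof}

\section{Application: failure of semiadditivity}\label{s:semi}

In this section, we prove Theorem \ref{semiIntro}. By a \emph{kernel} we mean a continuous function $k$ on $\G \setminus \{0\}$, scalar or vector valued, such that $k \circ \delta_{r} = r^{1 - Q}k$ for $r > 0$. We write $T_{k}\mu := \mu \ast k$, and we identify absolutely continuous measures with their densities. If $\mu \in C_{c}(\G)$, then $T_{k}\mu$ is continuous and vanishes at infinity. For a map of the form $S(q) = p\,\delta_{r}(q)$, homogeneity gives
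\begin{equation}\label{scaling}
T_{k}(r^{Q - 1}S_{\sharp}\mu) \circ S = T_{k}\mu.
\end{equation}
A \emph{profile} is a continuous probability density with compact support in $B(0,1)$.

\subsection{Cantor sets and random walks}
Let $\rho \in C_{c}(\G)$ be a probability density, and let $h > 0$. Choose a maximal $h$-separated set $\{p_{\alpha}\} \subset \spt \rho$. Partition $\spt \rho$ into Borel cells by assigning each point to a nearest $p_{\alpha}$, and let $m_{\alpha}$ be the $\rho$-measure of the cell of $p_{\alpha}$. We call $\{(p_{\alpha},m_{\alpha})\}$ an \emph{$h$-discretisation} of $\rho$. Note that
\begin{equation}\label{smallMass}
0 < m_{\alpha} \lesssim \|\rho\|_{\infty}h^{Q}, \quad \text{so} \quad \max_{\alpha} m_{\alpha}^{1/(Q - 1)} = o(h) \quad \text{as } h \to 0.
\end{equation}

\begin{lemma}\label{discretisation}
Fix $\rho$ as above, a kernel $k$, and $\epsilon > 0$. The following holds for all sufficiently small $h$. Let $\mu = \sum_{\alpha} \mu_{\alpha}$, where $\mu_{\alpha} \geq 0$ is any continuous density of mass $m_{\alpha}$ supported in $B(p_{\alpha},h/10)$. Then
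\begin{displaymath}
\Big\|T_{k}\mu - T_{k}\rho - \sum_{\alpha} \chi_{B(p_{\alpha},h/3)}T_{k}\mu_{\alpha}\Big\|_{\infty} \leq \epsilon.
\end{displaymath}
\end{lemma}

\begin{proof}
Given $r > 0$, write $k = k_{0} + k_{1}$, where $|k_{0}| \leq |k|\chi_{B(0,r)}$, and $k_{1}$ is continuous on $\G$ and vanishes at infinity. We estimate the expression in the lemma separately for $k_{0}$ and $k_{1}$, at a point $p \in \G$.

We have $|\rho \ast k_{0}(p)| \lesssim r$. For $t \geq h/3$, the ball $B(p,t)$ contains $\lesssim (t/h)^{Q}$ of the points $p_{\alpha}$. Hence
\begin{displaymath}
\sum_{d(p,p_{\alpha}) \geq h/3} |\mu_{\alpha} \ast k_{0}(p)| \lesssim \sum_{h/3 \leq d(p,p_{\alpha}) \leq 2r} h^{Q}d(p,p_{\alpha})^{1 - Q} \lesssim r.
\end{displaymath}
Fix $r$ so that the total contribution of $k_{0}$ is at most $\epsilon/2$.

The measure $\mu$ is obtained from $\rho$ by moving mass a distance at most $2h$. Since $k_{1}$ is uniformly continuous under left and right translations, $\|(\mu - \rho) \ast k_{1}\|_{\infty} \to 0$ as $h \to 0$, uniformly in the choice of the $\mu_{\alpha}$. Finally, $p$ lies in at most one ball $B(p_{\alpha},h/3)$, and $|\mu_{\alpha} \ast k_{1}(p)| \leq m_{\alpha}\|k_{1}\|_{\infty} \to 0$.
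\end{proof}

We now iterate the lemma. Fix a kernel $k$ and profiles $\rho_{1},\ldots,\rho_{J}$. Given an integer $N \geq 1$, take an $h$-discretisation $\{(p_{i,\alpha},m_{i,\alpha})\}_{\alpha}$ of each $\rho_{i}$, and put $r_{i,\alpha} := m_{i,\alpha}^{1/(Q - 1)}$. A \emph{step of type $i$} is the random vector $T_{k}\rho_{i}(p_{i,\alpha})$, where $\alpha$ is drawn with probability $m_{i,\alpha}$. We choose $h = h(N)$ so small that, for all $i$ and $\alpha$:
\begin{itemize}
\item[(i)] $\overline{B}(p_{i,\alpha},r_{i,\alpha}) \subset B(p_{i,\alpha},h/10) \cap B(0,1)$;
\item[(ii)] Lemma \ref{discretisation} holds for $\rho_{i}$ with $\epsilon = 1/(2N)$, and $T_{k}\rho_{i}$ oscillates by at most $1/(2N)$ on $B(p_{i,\alpha},h/3)$;
\item[(iii)] the mean and the covariance matrix of a step of type $i$ are within $1/N$ of those of the function $T_{k}\rho_{i}$ with respect to $\rho_{i}$.
\end{itemize}
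This is possible by \eqref{smallMass} and the continuity of $T_{k}\rho_{i}$.

A \emph{controlled walk} starts at $W_{0} = 0$. At time $j$, depending on the previous draws, it either stops, or selects a type $i$ and adds a newly drawn step of that type to $W_{j}$. It must stop at some time $\tau \leq N$. An \emph{outcome} $w$ is a complete sequence of draws; there are finitely many of them.

\begin{proposition}\label{realisation}
For every controlled walk, there are disjoint closed balls $B_{w} \subset \overline{B}(0,1)$, indexed by the outcomes, and a continuous probability density $\mu$ supported in the union of their interiors, with the following properties.
\begin{itemize}
\item[(a)] The radius of $B_{w}$ is $\PP(w)^{1/(Q - 1)}$.
\item[(b)] $|T_{k}\mu - W_{\tau}(w)| \leq C_{2}$ on $B_{w}$.
\item[(c)] Every value of $T_{k}\mu$ on $\G$ lies within $C_{2}$ of $W_{j}(w)$, for some $w$ and $j \leq \tau(w)$.
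\end{itemize}
Here $C_{2} := 1 + \max_{i} \|T_{k}\rho_{i}\|_{\infty}$ is independent of $N$.
\end{proposition}

\begin{proof}
Keeping $N$ and $h$ fixed, we prove the statement for walks with $\tau \leq n$ by induction on $n \leq N$, with $C_{2} - 1 + n/N$ in place of $C_{2}$. If the walk stops immediately, take $\mu := \rho_{1}$ and the single ball $\overline{B}(0,1)$.

Otherwise, let $i$ be the type of the first step. Conditionally on the first draw $\alpha$, the process $W_{j + 1} - W_{1}$ is a controlled walk with at most $n - 1$ steps. Let $\mu^{\alpha}$ be the density which the inductive hypothesis assigns to it. Put
\begin{displaymath}
S_{\alpha}(q) := p_{i,\alpha}\,\delta_{r_{i,\alpha}}(q) \quad \text{and} \quad \mu := \sum_{\alpha} m_{i,\alpha}(S_{\alpha})_{\sharp}\mu^{\alpha}.
\end{displaymath}
The new balls are the images under $S_{\alpha}$ of the balls associated with $\mu^{\alpha}$. They are disjoint by (i), and they satisfy (a). By (ii) and \eqref{scaling},
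\begin{displaymath}
|T_{k}\mu(p) - T_{k}\rho_{i}(p_{i,\alpha}) - T_{k}\mu^{\alpha}(S_{\alpha}^{-1}p)| \leq 1/N, \qquad p \in B(p_{i,\alpha},h/3).
\end{displaymath}
Since $T_{k}\rho_{i}(p_{i,\alpha}) = W_{1}$, this gives (b), and also (c) for $p \in \bigcup_{\alpha} B(p_{i,\alpha},h/3)$. At all other points $|T_{k}\mu - T_{k}\rho_{i}| \leq 1/N$, so (c) holds with $j = 0$.
\end{proof}

\subsection{The drift of a profile}
The \emph{drift} of a profile $\rho$ is the vector
\begin{displaymath}
b(\rho) := \int R\rho \, d\rho = \iint K(q^{-1}p)\rho(p)\rho(q) \, dp \, dq \in \R^{m}.
\end{displaymath}
In Euclidean space it always vanishes. In general, $K \circ \delta_{-1} = -K$, so
\begin{equation}\label{flip}
b(\rho \circ \delta_{-1}) = -b(\rho).
\end{equation}
We will also use the following fact about an arbitrary kernel $k$:
\begin{equation}\label{polarisation}
\int T_{k}\rho \, d\rho = 0 \text{ for all profiles } \rho \quad \Longleftrightarrow \quad k(p) + k(p^{-1}) \equiv 0.
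\end{equation}
The implication from right to left is clear. For the other one, polarisation shows that $\iint [k(q^{-1}p) + k(p^{-1}q)]\rho(p)\rho'(q) \, dp \, dq = 0$ for all profiles $\rho,\rho'$. Now let $\rho$ and $\rho'$ concentrate at two distinct points, and use homogeneity.

Fix a unit vector $e \in \R^{m}$, and define the odd kernel $k_{-}(p) := e \cdot [K(p^{-1}) - K(p)]$.

\begin{lemma}\label{profiles}
Assume that no non-zero vector in $V_{1}$ is central. Then there are $c > 0$ and profiles $\rho_{1},\ldots,\rho_{J}$ such that
\begin{itemize}
\item[(a)] for every unit vector $v \in \R^{m}$, there is $i$ with $v \cdot b(\rho_{i}) \leq -2c$;
\item[(b)] for every $i$, the function $T_{k_{-}}\rho_{i}$ has mean zero and variance at least $2c$ with respect to $\rho_{i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $v \in V_{1}$ is orthogonal to all drifts. By \eqref{polarisation} and \eqref{symPart}, $G$ is constant along each curve $r \mapsto \exp(-rv)\,p\,\exp(rv)$, $p \neq 0$. Since $G$ is positive and vanishes at infinity, these curves are bounded. They are polynomial in exponential coordinates, so they are constant. Thus $v$ is central, and $v = 0$. We have shown that the drifts span $\R^{m}$. By \eqref{flip}, finitely many profiles satisfy (a) for some $c > 0$.

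The mean in (b) vanishes for every profile by \eqref{polarisation}. Differentiating the identity $G(\exp(re)) = |r|^{2 - Q}G(\exp e)$ at $r = \pm 1$, we find that
\begin{displaymath}
k_{-}(\exp e) = 2(Q - 2)G(\exp e) \neq 0.
\end{displaymath}
So, some profile $\rho_{\ast}$ has $T_{k_{-}}\rho_{\ast}(0) \neq 0$. After a small perturbation, also $\rho_{\ast}(0) > 0$. For all but at most one $t \in (0,1)$, the profile $(1 - t)\rho_{i} + t\rho_{\ast}$ has the same two properties, and then the corresponding variance is positive by continuity. We replace each $\rho_{i}$ by such a profile, with $t$ so small that (a) persists for a smaller $c$.
\end{proof}

\subsection{Proof of Theorem \ref{semiIntro}}

\subsubsection{Groups without central horizontal vectors}
Assume first that Lemma \ref{profiles} applies. Fix the profiles from that lemma, and the kernel
\begin{displaymath}
k(p) := (K(p),\,e \cdot K(p^{-1})) \in \R^{m} \times \R, \quad \text{so that} \quad T_{k}\mu = (R\mu,\,R^{\ast}(\mu e)).
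\end{displaymath}
Let $A$ be a large integer, and let $N := A^{6}$. All the constants below are independent of $A$.

We define a controlled walk $W_{j} = (Y_{j},Z_{j}) \in \R^{m} \times \R$. At time $j$, select a type $i$ with $Y_{j} \cdot b(\rho_{i}) \leq -2c|Y_{j}|$. Let $M_{j}$ be the martingale obtained from $Z_{j} - e \cdot Y_{j}$ by subtracting the conditional mean from each increment. By (iii) and Lemma \ref{profiles}(b), the increments of $M_{j}$ are bounded and have conditional variance at least $c$, and
\begin{equation}\label{martingale}
|M_{j} - (Z_{j} - e \cdot Y_{j})| \leq 2, \qquad j \leq N.
\end{equation}
We stop at the first time $\tau$ at which
\begin{displaymath}
|M_{\tau}| \geq A^{2}, \quad \text{or} \quad |Y_{\tau}| \geq A, \quad \text{or} \quad \tau = N.
\end{displaymath}

The last two alternatives are unlikely. First, $c\,\EE\tau \leq \EE M_{\tau}^{2} \lesssim A^{4}$, so $\PP(\tau = N) \lesssim A^{-2}$. Second, we use the inequality
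\begin{displaymath}
|y + \xi| \leq |y| + \frac{y \cdot \xi}{|y|} + \frac{|\xi|^{2}}{2|y|}.
\end{displaymath}
Together with (iii) and the selection rule, it shows that the bounded random variable $|Y_{j + 1}| - |Y_{j}|$ has conditional mean at most $-c/2$ whenever $|Y_{j}|$ exceeds a fixed constant. Hence, for a small fixed $\theta > 0$,
\begin{displaymath}
\EE[\exp(\theta|Y_{j + 1}|) \mid \text{the first $j$ draws}] \leq \exp(\theta|Y_{j}|) + C, \qquad j < \tau.
\end{displaymath}
Thus $\EE\exp(\theta|Y_{\tau}|) \lesssim N$, and $\PP(|Y_{\tau}| \geq A) \lesssim A^{6}\exp(-\theta A) \lesssim A^{-2}$. Altogether,
\begin{equation}\label{badProb}
\PP(|M_{\tau}| < A^{2}) \lesssim A^{-2}.
\end{equation}

Let $\mu$ and $B_{w}$ be given by Proposition \ref{realisation}. Let $E_{+}$, $E_{-}$, and $E_{0}$ be the unions of the balls $B_{w}$ with $M_{\tau}(w) \geq A^{2}$, with $M_{\tau}(w) \leq -A^{2}$, and with $|M_{\tau}(w)| < A^{2}$, respectively. Since $|Y_{j}| \leq A + C$ for all $j \leq \tau$, part (c) of the proposition gives $\|R\mu\|_{\infty} \lesssim A$. Therefore
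\begin{equation}\label{unionLarge}
\kappa(E_{+} \cup E_{-} \cup E_{0}) \gtrsim A^{-1}.
\end{equation}
By part (b) and \eqref{martingale}, we have $R^{\ast}(\pm\mu e) \geq A^{2}/2$ on $E_{\pm}$. Since $\|\mu e\|_{L^{1}} = 1$, Corollary \ref{dual} gives $\kappa(E_{\pm}) \lesssim A^{-2}$. By part (a), \eqref{growth}, and \eqref{badProb}, also $\kappa_{+}(E_{0}) \lesssim A^{-2}$. Using Theorem \ref{mainIntro}, we arrive at
\begin{equation}\label{piecesSmall}
\kappa(E_{+}) + \kappa(E_{-}) + \kappa(E_{0}) \lesssim A^{-2}.
\end{equation}

If $\kappa(E_{+} \cup E_{-}) \geq A^{-3/2}$, we take $(E,F) := (E_{+},E_{-})$. Otherwise, we take $(E,F) := (E_{+} \cup E_{-},E_{0})$. In both cases, \eqref{unionLarge} and \eqref{piecesSmall} show that $\kappa(E \cup F) > 0$ and
\begin{displaymath}
\kappa(E) + \kappa(F) \lesssim A^{-1/2}\kappa(E \cup F).
\end{displaymath}
This proves the theorem for the groups under consideration, which include all Heisenberg groups. The sets $E$ and $F$ lie in $\overline{B}(0,1)$.

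\subsubsection{The general case}
Splitting off the central vectors of $V_{1}$ orthogonally, we can write $\G = \G_{0} \times \R^{l}$, with points $(p,y)$. Here $\G_{0}$ is non-abelian and has no non-zero central horizontal vectors, and $\Delta$ is the sum of a sub-Laplacian on $\G_{0}$ and the Laplacian on $\R^{l}$. We mark the objects on $\G_{0}$ by the subscript $0$. By the previous case, it suffices to show that
\begin{displaymath}
\kappa_{+}(E \times [0,1]^{l}) \sim \kappa_{0,+}(E), \qquad E \subset \overline{B}_{0}(0,1) \text{ compact}.
\end{displaymath}

Let $\mu$ be admissible for $\kappa_{0,+}(E)$. The function $u(p,y) := \mu \ast G_{0}(p)$ is $1$-Lipschitz on $\G$, and $-\Delta u = \mu \times dy$. Apply Lemma \ref{localisation} with a fixed non-negative cut-off $\psi_{1}(p)\psi_{2}(y)$, where $\psi_{1} = 1$ on $\overline{B}_{0}(0,1)$, and $\psi_{2} \not\equiv 0$ is supported in $[0,1]^{l}$. This gives the inequality ``$\gtrsim$''.

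Conversely, let $\mu$ be admissible for $\kappa_{+}(E \times [0,1]^{l})$. Then $\mu(\G) \lesssim 1$ by \eqref{growth}, so $|R\mu(p,y)| \lesssim (1 + |y|)^{1 - Q}$ almost everywhere. Since $Q - 2 > l$, we have $G_{0}(p) = \int G(p,y) \, dy$. The projection $\mu_{0}$ of $\mu$ to $\G_{0}$ therefore satisfies $|R_{0}\mu_{0}(p)| \leq \int |R\mu(p,y)| \, dy \lesssim 1$ for almost every $p$. This gives ``$\lesssim$'', and completes the proof of Theorem \ref{semiIntro}. \qed

\section{Application: removable sets determine the sub-Laplacian}\label{s:rigid}

Here we prove Theorem \ref{rigidIntro}. The group is $\He^{n}$, with exponential coordinates $(z,t) \in V_{1} \times \R$. The bracket is $[z,v] = (\Omega z \cdot v)\partial_{t}$, for an invertible linear map $\Omega$ of $V_{1} = \R^{2n}$.

Let $G'$ be the fundamental solution of $-\Delta'$. We define $K' := \nabla G'$, using the same gradient as for $\Delta$, and we let $R'$, $b'$, $\kappa'$, and $\kappa_{+}'$ be the corresponding objects. Using the gradient associated with $\Delta'$ would only change the capacities by bounded factors. So, the results of Sections \ref{s:prelim} and \ref{s:main} apply to $\kappa'$ and $\kappa_{+}'$.

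\subsection{The two capacities are not comparable}

\begin{lemma}\label{twoDrifts}
There are profiles $\rho_{1},\ldots,\rho_{J}$ with $\sum_{i} b(\rho_{i}) = 0$ and $\sum_{i} b'(\rho_{i}) \neq 0$.
\end{lemma}

\begin{proof}
We first find real numbers $c_{i}$ and profiles $\rho_{i}$ such that $\sum c_{i}b(\rho_{i}) = 0$ and $\sum c_{i}b'(\rho_{i}) \neq 0$. If there were none, we would have $b' = Lb$ for some linear map $L$ of $V_{1}$. By \eqref{symPart},
\begin{displaymath}
K(p) + K(p^{-1}) = \partial_{t}G(p)\,\Omega z, \qquad K'(p) + K'(p^{-1}) = \partial_{t}G'(p)\,\Omega z, \qquad p = (z,t).
\end{displaymath}
Applying \eqref{polarisation} to $K' - LK$ would give $\partial_{t}G'(p)\,\Omega z = \partial_{t}G(p)\,L\Omega z$. Both $G$ and $G'$ vanish at infinity, so integration in $t$ yields
\begin{displaymath}
G'(z,t)\,\Omega z = G(z,t)\,L\Omega z, \qquad z \neq 0.
\end{displaymath}
Every non-zero vector is then an eigenvector of $L$. So $L$ is a scalar, and $G' = \gamma G$ for some $\gamma > 0$. For a test function $\zeta$, we get $\gamma\Delta'\zeta = -\Delta'((\Delta\zeta) \ast G') = \Delta\zeta$. This contradicts the assumption that $\Delta$ and $\Delta'$ are not proportional.

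Since \eqref{flip} holds for both $b$ and $b'$, we may take all $c_{i} > 0$. After multiplying by a common factor, all $c_{i} \geq 1$. Replacing $\rho_{i}$ by its push-forward under $\delta_{r}$, with $r = c_{i}^{1/(1 - Q)} \leq 1$, multiplies both drifts by $c_{i}$. This produces the desired profiles.
\end{proof}

\begin{proposition}\label{notComparable}
For every $\epsilon > 0$, there are a compact set $E \subset \overline{B}(0,1)$ and a non-zero continuous density $\omega \geq 0$ supported in the interior of $E$, such that
\begin{displaymath}
\|R\omega\|_{\infty} \leq \epsilon \quad \text{and} \quad \kappa'(E) \leq \epsilon\,\omega(E).
\end{displaymath}
\end{proposition}

\begin{proof}
Fix the profiles from Lemma \ref{twoDrifts}. Let $e$ be the unit vector in the direction of $\sum b'(\rho_{i})$, and let $k(p) := (K(p),\,e \cdot K'(p^{-1}))$. The mean of $T_{k}\rho_{i}$ with respect to $\rho_{i}$ is $(b(\rho_{i}),\,e \cdot b'(\rho_{i}))$.

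For large $N$, consider the walk $(Y_{j},Z_{j})$, $j \leq N$, which runs through the types $1,\ldots,J$ cyclically. Its steps are bounded and independent. By (iii), there are constants $c,C > 0$, independent of $N$, such that $|\EE Y_{j}| \leq C$ for $j \leq N$, and $\EE Z_{N} \geq 3cN$. We stop the walk as soon as $|Y_{j}| \geq N^{3/4}$ or $j = N$. Call an outcome \emph{good} if $\tau = N$ and $Z_{N} \geq 2cN$. By Hoeffding's inequality, applied to the unstopped walk, the other outcomes have total probability $\lesssim 1/N$.

Let $\mu$ and $B_{w}$ be given by Proposition \ref{realisation}. Write $E := \bigcup B_{w} = E_{1} \cup E_{0}$, where $E_{1}$ corresponds to the good outcomes. Then
\begin{displaymath}
\|R\mu\|_{\infty} \lesssim N^{3/4}, \qquad (R')^{\ast}(\mu e) \geq cN \text{ on } E_{1}, \qquad |(R')^{\ast}(\mu e)| \leq CN \text{ on } E_{0}.
\end{displaymath}
Let $\nu$ be a positive measure on $E$ with $\|R'\nu\|_{\infty} \leq 1$. By \eqref{growth} and part (a) of the proposition, $\nu(E_{0}) \lesssim 1/N$. By \eqref{duality},
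\begin{displaymath}
1 \geq \int (R')^{\ast}(\mu e) \, d\nu \geq cN\nu(E_{1}) - CN\nu(E_{0}).
\end{displaymath}
Hence $\nu(E) \lesssim 1/N$, and Theorem \ref{mainIntro} gives $\kappa'(E) \lesssim 1/N$. The density $\omega := N^{-7/8}\mu$ now works, provided that $N$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{rigidIntro}}
Let $E_{j}$ and $\omega_{j}$ be given by Proposition \ref{notComparable} with $\epsilon = 2^{-j}$. We will construct compact sets $H_{0} \supset H_{1} \supset \cdots$ and continuous probability densities $\mu_{j}$, supported in the interior of $H_{j}$, such that
\begin{equation}\label{induction}
\|R\mu_{j} - R\mu_{j - 1}\|_{\infty} \leq 2^{1 - j} \quad \text{and} \quad \kappa'(H_{j}) \lesssim 2^{-j}, \qquad j \geq 1.
\end{equation}
Let $H_{0} := \overline{B}(0,1)$, and let $\mu_{0}$ be any profile. Given $\mu_{j - 1}$, take an $h$-discretisation $\{(p_{\alpha},m_{\alpha})\}$ of it. Define $r_{\alpha}$ by $r_{\alpha}^{Q - 1}\omega_{j}(E_{j}) = m_{\alpha}$, and put
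\begin{displaymath}
S_{\alpha}(q) := p_{\alpha}\,\delta_{r_{\alpha}}(q), \qquad H_{j} := \bigcup_{\alpha} S_{\alpha}(E_{j}), \qquad \mu_{j} := \sum_{\alpha} r_{\alpha}^{Q - 1}(S_{\alpha})_{\sharp}\omega_{j}.
\end{displaymath}
If $h$ is small enough, then $r_{\alpha} < h/10$ by \eqref{smallMass}, and $H_{j} \subset H_{j - 1}$. Decreasing $h$ further, we obtain the first estimate in \eqref{induction} from Lemma \ref{discretisation} and \eqref{scaling}.

To prove the second estimate, let $\nu$ be admissible for $\kappa'(H_{j})$. Choose standard cut-off functions $\psi_{\alpha} \in C_{c}^{\infty}(B(p_{\alpha},h/3))$ with $\psi_{\alpha} = 1$ on $B(p_{\alpha},h/5)$. Then $\nu = \sum \psi_{\alpha}\nu$. The distribution $\psi_{\alpha}\nu$ is supported on $S_{\alpha}(E_{j})$, and $\|R'(\psi_{\alpha}\nu)\|_{\infty} \lesssim 1$ by Lemma \ref{localisation}. Therefore
\begin{displaymath}
|\langle \nu,1 \rangle| \lesssim \sum_{\alpha} r_{\alpha}^{Q - 1}\kappa'(E_{j}) \leq 2^{-j}\sum_{\alpha} m_{\alpha} = 2^{-j}.
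\end{displaymath}
This completes the construction.

The compact set $H := \bigcap H_{j}$ has $\kappa'(H) = 0$, so it is removable for $\Delta'$. Any weak limit $\mu$ of a subsequence of $(\mu_{j})$ is a probability measure on $H$, and $R\mu \in L^{\infty}$ by \eqref{induction}. So, $H$ is not removable for $\Delta$. \qed

\begin{proof}[Proof of Corollary \ref{autoIntro}]
Let $\Delta' := \lambda^{-2}X^{2} + \lambda^{2}Y^{2}$. Then $\Delta'(u \circ A) = (\Delta u) \circ A$, so a compact set $E$ is removable for $\Delta'$ if and only if $A(E)$ is removable for $\Delta$. Now apply Theorem \ref{rigidIntro}.
\end{proof}

\section{Problems and remarks}

\subsection{Capacity and $L^{2}$-boundedness}
In $\R^{d}$, the capacity $\kappa(E)$ is comparable to the supremum of $\mu(E)$ over the measures $\mu$ on $E$ which satisfy $\mu(B(p,r)) \leq r^{d - 1}$, and for which the truncations of $R$ have norm at most $1$ on $L^{2}(\mu)$; see \cite{To03,Vo}. This class of measures is closed under restriction to subsets, and any class with that property defines a subadditive set function. Theorem \ref{semiIntro} therefore rules out every formula of this type in a non-abelian Carnot group. In particular, the $L^{\infty}$-condition in the definition of $\kappa_{+}$ cannot be replaced by $L^{2}$-boundedness in Theorem \ref{mainIntro}.

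\subsection{Other groups and other equations}
In the proof of Theorem \ref{rigidIntro}, the structure of $\He^{n}$ was only used in Lemma \ref{twoDrifts}. In $\R^{d}$, all Laplacians have the same removable sets, by (C).

\begin{question}
On which Carnot groups do the removable sets determine the sub-Laplacian up to a constant factor?
\end{question}

The proof of Theorem \ref{main} relies on the equation only through Lemma \ref{mainLemma}. It seems plausible that it can be adapted to the Lipschitz caloric capacity of Mateu, Prat, and Tolsa \cite{MPT}, whose kernel is not odd either. We have not carried this out. The weak limits in Section \ref{s:main} need not preserve the continuity of $R\nu$, so our argument also leaves the following question open.

\begin{question}
Does Theorem \ref{mainIntro} remain true in non-abelian groups if the Riesz transforms in \eqref{kappa} and \eqref{kappaPlus} are required to be continuous?
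\end{question}

\end{document}
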